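# HÖRMANDER'S THEOREM FOR LIPSCHITZ COEFFICIENTS

Claude

*Autonomous unpublished manuscript*

Consider in $\mathbb R^n$ the Itô equation

$$X^x_t=x+\int_0^t b(X^x_s)\,ds+\sum_{j=1}^m\int_0^t\sigma_j(X^x_s)\,dW^j_s,\tag{1}$$

where $b,\sigma_1,\dots,\sigma_m$ are Lipschitz. Its solution has a density if the $\sigma_j(x)$ span $\mathbb R^n$ (cf. [4]). We show that this regularity of the coefficients also suffices when the missing directions are supplied by brackets, although the brackets are then defined only almost everywhere. Here is the simplest case.

**PROPOSITION 1.** *Suppose that the vectors $\sigma_j(x_0)$ and $v_{ij}$ span $\mathbb R^n$ whenever each $v_{ij}$ is taken in the convex hull of the limit values of $[\sigma_i,\sigma_j]$ at $x_0$. Then for $t>0$ the law of $X^{x_0}_t$ has a density, which is Hölder continuous near $x_0$. Moreover $x\mapsto\mathbb E f(X^x_t)$ is of class $C^{1,\gamma}$ near $x_0$, for some $\gamma>0$ and every bounded Borel function $f$.*

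Part I states the general theorem. It covers brackets of any order, including those with the drift, chains of equations, and Lipschitz fields satisfying a subelliptic inequality. Part II reduces it to an approximate integration by parts. This is derived from the subelliptic inequality in Part III, and from the bracket conditions in Part IV, which ends with two counterexamples.

## I. STATEMENT OF THE THEOREM

a) We fix a point $x_0$ and write $B_R=B(x_0,R)$ and $P_tf(x)=\mathbb Ef(X^x_t)$. The norm of a random variable in $L^p$ is $\|\cdot\|_p$, while $\|\cdot\|_{L^p}$ refers to Lebesgue measure. For $x,y$ in a bounded set, $\varepsilon\le1$ and $p<\infty$, the inequalities of Burkholder and Gronwall give

$$\Big\|\sup_{s\le\varepsilon}|X^x_s-x|\Big\|_p\le C_p\sqrt\varepsilon,\qquad
\Big\|\sup_{s\le\varepsilon}|X^y_s-X^x_s-(y-x)|\Big\|_p\le C_p\sqrt\varepsilon\,|y-x|.\tag{2}$$

In particular, the probability of travelling a fixed distance before time $\varepsilon$ is smaller than any power of $\varepsilon$.

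We denote by $\nabla V$ the Jacobian matrix of a vector field, and set $[U,V]=\nabla V\,U-\nabla U\,V$ and

$$T_iV=[\sigma_i,V]\quad(1\le i\le m),\qquad
T_0V=[b,V]+\sum_{i=1}^m\Big(\tfrac12\nabla^2V(\sigma_i,\sigma_i)-\nabla\sigma_i\,T_iV\Big).\tag{3}$$

For smooth coefficients $T_0V=[\sigma_0,V]+\frac12\sum_iT_i^2V$, where $\sigma_0$ is the Stratonovich drift.

To a word $I=(i_1,\dots,i_q)$ in the letters $0,\dots,m$, possibly empty, correspond the brackets $V_{j,I}=T_{i_q}\cdots T_{i_1}\sigma_j$. The letter $0$ has weight 2 and the others have weight 1. Given integers $k,l\ge1$, the word is *of type $(k,l)$* if its weight is at most $k$ and if the letters after its first $0$, when there is one, have total weight at most $l-1$. Each monomial of $V_{j,I}$ then contains at most $k$ derivatives in all, of which at most $l$ fall on $b$.

Finally, for a bounded measurable field of matrices $\mathbf V$, let $\operatorname{co}_{x_0}\mathbf V$ be the intersection over $R>0$ of the closed convex hulls of the essential range of $\mathbf V$ on $B_R$.

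b) We consider three hypotheses at $x_0$.

**(H1)** For some $k,l\ge1$, near $x_0$ one has $\sigma_j\in W^{k,\infty}$ and $b\in W^{l,\infty}$, and every matrix of $\operatorname{co}_{x_0}\mathbf V$ has rank $n$. Here the columns of $\mathbf V$ are the $V_{j,I}$ with $I$ of type $(k,l)$.

**(H2)** There are subspaces $F_1\subset\dots\subset F_r=\mathbb R^n$ with the following properties. Near $x_0$, the span of the $\sigma_j(x)$ is $F_1$, and $\nabla b\,F_a\subset F_{a+1}$ almost everywhere for $a<r$. Moreover $F_a+AF_a=F_{a+1}$ for every $A\in\operatorname{co}_{x_0}\nabla b$.

**(H3)** There are $s,R,C>0$ such that

$$\|v\|^2_{H^s}\le C\Big(\sum_j\|\sigma_j\cdot\nabla v\|^2_{L^2}+\|v\|^2_{L^2}\Big),\qquad v\in C_c^\infty(B_R).\tag{4}$$

For smooth coefficients (H1) is the parabolic Hörmander condition. In general its highest brackets are merely bounded and measurable. Hypotheses (H2) and (H3) ask for nothing beyond Lipschitz continuity, whatever the order of degeneracy.

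**THEOREM 2.** *Let the coefficients of (1) be Lipschitz and satisfy one of (H1), (H2), (H3) at $x_0$. There are a ball $B$ centred at $x_0$ and constants $\gamma,N,C>0$ such that, for all $t>0$:*

*a) for every bounded Borel function $f$,*
$$\|P_tf\|_{C^{1,\gamma}(B)}\le C(t\wedge1)^{-N}\|f\|_\infty\,;$$

*b) for every $x\in B$, the law of $X^x_t$ is absolutely continuous on $\mathbb R^n$;*

*c) for every $x\in\mathbb R^n$, the restriction of this law to $B$ has a density $p_t(x,\cdot)$, and*
$$\|p_t(x,\cdot)\|_{C^{0,\gamma}(B)}\le C(t\wedge1)^{-N}.$$

Proposition 1 follows from the case $k=l=1$ of (H1). We have not determined the best values of $\gamma$ and $N$.

c) For smooth coefficients the result is due to Hörmander [12], and its probabilistic proof to Malliavin [16], Bismut [2], and Kusuoka and Stroock [14]. The convexity in (H1) comes from the nonsmooth Chow theorems of Rampazzo and Sussmann [19] and of Feleqi and Rampazzo [9].

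The closest results known to us all require some continuity of the highest brackets. Bramanti, Brandolini, Manfredini and Pedroni [5] construct a local fundamental solution when these are Hölder continuous. Bally and Caramellino [1] treat first order brackets, using further Malliavin derivatives. For chains of the form (H2), the density bounds of Delarue and Menozzi [8] and the gradient bounds of [6] and [22] impose a modulus of continuity on the blocks of $\nabla b$ that transmit the noise. Several of these works give sharper bounds than ours, or allow other coefficients to be less regular.

For equations in divergence form, Hölder continuity of solutions is known under conditions of doubling and Poincaré type (cf. [21]), and for kinetic equations whose transport field depends only on the velocity (cf. [23]). Under (H3) we use no such condition, and we obtain the full Euclidean gradient.

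**COROLLARY 3.** *If one of the three hypotheses holds at each point, then $P_t$ has a density $p_t(x,y)$ such that $p_t$ and $\nabla_xp_t$ are locally Hölder continuous in $(x,y)$. Distinct ergodic invariant probabilities have disjoint supports.*

*Proof.* Apply a) and c) to $p_t(\cdot,y)=P_{t/2}\,p_{t/2}(\cdot,y)$ and to its increments in $y$. Two distinct ergodic probabilities are mutually singular. Hence some continuous function $P_t\mathbf 1_A$ equals $1$ on the support of the first and $0$ on that of the second. ∎

**Remark 4.** Take a chain of oscillators with pinning potential $U$ and nearest neighbour interaction $V$, the first particle being coupled to a Langevin bath. If $U'$ and $V'$ are Lipschitz and $V''\ge c>0$, then (H2) holds everywhere. The spaces $F_a$ are obtained by adding successively the directions $\partial_{p_1},\partial_{q_1},\partial_{p_2},\partial_{q_2},\dots$

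## II. APPROXIMATE INTEGRATION BY PARTS

Given $x,\varepsilon,q,M$, put
$$[f]=\|f(X^x_\varepsilon)\|_q+\|f\|_{L^q}+\varepsilon^M\|f\|_\infty .$$

**DEFINITION 5.** *Equation (1) has property (P) at $x_0$ if there are $R\in\,]0,\frac14]$ and $N\ge1$ such that, for every $q\in\,]1,2]$ and every $M>0$,*

$$|\mathbb E\,\nabla f(X^x_\varepsilon)|\le C_{q,M}\big(\varepsilon^{-N}[f]+\sqrt\varepsilon\,[\nabla f]\big),\qquad x\in B_{2R},\ \ 0<\varepsilon\le1,\ \ f\in C^1_c.\tag{5}$$

Only small $\varepsilon$ matter in (5). Property (P) is local: by (2) and the last term of $[f]$, it is preserved when the coefficients are changed outside a neighbourhood of $x_0$, or when fields vanishing near $x_0$ are added. It also passes to the limit along uniformly convergent coefficients with bounded Lipschitz constants, provided the constants in (5) are uniform. It implies

$$|\mathbb E\,\nabla g(X^x_\varepsilon)|\le C\big(\varepsilon^{-N}\|g\|_\infty+\sqrt\varepsilon\,\|\nabla g\|_\infty\big),\qquad x\in B_{2R},\ \ g\in C_c^1(B_3).\tag{6}$$

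Gradient inequalities with a small remainder of this kind are used by Hairer and Mattingly [11] for large times. Here the remainder is small for short times, and it can be removed altogether.

**PROPOSITION 6.** *Inequality (6) implies assertion a) of Theorem 2, with constants depending only on $R$ and on those in (2) and (6).*

*Proof.* By the semigroup property we may take $t\le1$. Let $f$ be Lipschitz with $|f|\le1$, and put $u_s=P_sf$. By (2) the functions $u_s$, $s\le1$, have a common finite Lipschitz constant.

a) Let $B'\subset B_{2R}$ be a closed ball and let $0<\varepsilon\le s\le 1$. Let $\Lambda\ge1$ bound the Lipschitz constants of $u_{s'}$ on $B'$ for $s-\varepsilon\le s'\le s$. Extend the restriction of $u_{s-\varepsilon}$ to $B'$ to a function $g$ vanishing outside $B_{3/2}$, with $|g|\le1$ and Lipschitz constant at most $2\Lambda$. If $x$ and $x+z$ lie in $B'$ at distance at least $d$ from its boundary, we claim that

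$$\big|u_s(x+z)-u_s(x)-\mathbb E\,[g(X^x_\varepsilon+z)-g(X^x_\varepsilon)]\big|\le C\Lambda|z|\sqrt\varepsilon/d.\tag{7}$$

Let $\tau$ be the minimum of $\varepsilon$ and the first time at which $X^x$ or $X^{x+z}$ reaches $\partial B'$. By optional stopping,
$$u_s(x+z)-u_s(x)=\mathbb E\,[u_{s-\tau}(X^{x+z}_\tau)-u_{s-\tau}(X^x_\tau)].$$
On $\{\tau=\varepsilon\}$ the integrand equals $g(X^{x+z}_\varepsilon)-g(X^x_\varepsilon)$. Both quantities are always bounded by $2\Lambda\sup_{r\le\varepsilon}|X_r^{x+z}-X^x_r|$, and $\mathbb P(\tau<\varepsilon)\le C\varepsilon/d^2$. By the Cauchy–Schwarz inequality their expectations differ by at most $C\Lambda|z|\sqrt\varepsilon/d$. By (2), replacing $X^{x+z}_\varepsilon$ with $X^x_\varepsilon+z$ costs $C\Lambda|z|\sqrt\varepsilon$. This proves (7).

b) Apply (6) to the translates $g(\cdot+\lambda z)$, $0\le\lambda\le1$, after mollification. The expectation in (7) is then at most $C|z|(\varepsilon^{-N}+\Lambda\sqrt\varepsilon)$ in absolute value.

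Let $\Lambda_j-1$ be the supremum of the Lipschitz constants of $u_s$ on $B_{(2-2^{-j})R}$, for $(1+2^{-j})t/2\le s\le t$. Taking $d=2^{-j-1}R$ and $\varepsilon=\kappa^24^{-j}t$, with $\kappa\le\frac12$, we get
$$\Lambda_j\le C(\kappa^2t)^{-N}4^{jN}+C\kappa\,\Lambda_{j+1},$$
where $C$ does not depend on $\kappa$. Choose $C\kappa\le\frac12\,4^{-N}$. The sequence $(\Lambda_j)$ is bounded, so iteration gives $\Lambda_0\le Ct^{-N}$. Thus

$$|P_tf(x)-P_tf(x')|\le Ct^{-N}|x-x'|\,\|f\|_\infty,\qquad x,x'\in B_R.\tag{8}$$

This is a bound on a total variation norm, so it holds for all bounded Borel $f$.

c) Return to (7) with $s=t$, $B'=\overline B_R$, $\varepsilon\le t/2$ and $\Lambda=Ct^{-N}$. Let $x,x'\in B_{R/2}$ and $|z|\le R/4$. The function $g(\cdot+z)-g$ is bounded by $2\Lambda|z|$, and we apply (8) to it at time $\varepsilon$. This gives
$$|u_t(x+z)-u_t(x)-u_t(x'+z)+u_t(x')|\le Ct^{-N}|z|\big(\varepsilon^{-N}|x-x'|+\sqrt\varepsilon\big).$$
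With $\gamma=1/(2N+1)$ and $\varepsilon=\frac t2|x-x'|^{2\gamma}$, the right side is at most $Ct^{-2N}|z|\,|x-x'|^\gamma$. This bound too extends to Borel functions with $|f|\le1$. The difference quotients of $P_tf$ are therefore bounded in $C^{0,\gamma}(B_{R/2})$, which proves the proposition. ∎

**COROLLARY 7.** *Inequality (6) implies assertion b) of Theorem 2.*

*Proof.* Suppose first that the coefficients have been mollified. Then $x\mapsto X^x_t$ is a diffeomorphism (cf. [13]). Its Jacobian matrix $J_t$ satisfies $\mathbb E(\det J_t)^{-1}\le C$, where $C$ depends only on $t$, the dimensions and the Lipschitz constants. For an open set $A$,
$$\int_BP_t\mathbf 1_A\,dx\le\Big(\mathbb E\int\mathbf 1_A(X^x_t)\det J_t\,dx\Big)^{1/2}\Big(\mathbb E\int_B\frac{dx}{\det J_t}\Big)^{1/2}\le C|A|^{1/2}.$$
By Fatou's lemma the bound persists for Lipschitz coefficients. So if $A$ is a Borel null set, $P_t\mathbf 1_A=0$ almost everywhere on $B$. By Proposition 6 this function is continuous on $B$, hence it vanishes there. ∎

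The next proof uses only the end of the time interval, as do those of Fournier and Printems [10] and of Debussche and Romito [7].

**PROPOSITION 8.** *Property (P) implies assertion c) of Theorem 2.*

*Proof.* We may take $t\le1$. Let $\mu$ be the law of $X^x_t$. Let $\phi\ge0$ be smooth, of integral $1$, supported in the unit ball and bounded below on the ball of radius $\frac12$. Put $\phi_r=r^{-n}\phi(\cdot/r)$ and $\rho_r=\mu*\phi_r$. Set $\gamma=1/(2N+1)$ and $r_0=Rt^{1/(2\gamma)}/16$.

Take $y\in B_R$, $r\le r_0$, $\varepsilon=r^{2\gamma}$ and $f=\phi_r(y-\cdot)$. For this $f$, inequality (5) holds at every starting point. Indeed, from outside $B_{2R}$ the support of $f$ is reached before time $\varepsilon$ with probability smaller than any power of $\varepsilon$. Integrate (5) against the law of $X^x_{t-\varepsilon}$ and use Jensen's inequality. Since $r\varepsilon^{-N}=\sqrt\varepsilon=r^\gamma$,
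$$r|\nabla\rho_r(y)|\le Cr^{\gamma-n}\big(\mu(B(y,r))^{1/q}+r^{n/q}+\varepsilon^M\big).$$
We have $\mu(B(y,r))\le Cr^n\rho_{2r}(y)$. Choosing $M=n/(2\gamma)$ and $q$ with $n(1-1/q)\le\gamma/2$, we obtain

$$r|\nabla\rho_r(y)|\le Cr^{\gamma/2}\big(1+\rho_{2r}(y)\big).\tag{9}$$

Let $r_j=2^{-j}r_0$, and let $S_j-1$ be the supremum of $\max(\rho_{r_j},\rho_{2r_j})$ on $B_{R/2+2r_j}$. From (9) and the identity
$$\rho_r-\rho_{2r}=(\rho_r-\rho_r*\phi_{2r})+(\rho_{2r}*\phi_r-\rho_{2r})$$
we get $|\rho_{r_j}-\rho_{r_{j-1}}|\le Cr_j^{\gamma/2}S_{j-1}$ on that ball, for $j\ge1$. Hence $S_j\le(1+Cr_j^{\gamma/2})S_{j-1}$, and $S_j\le CS_0\le Cr_0^{-n}$.

It follows that $\rho_{r_j}$ converges uniformly on $B_{R/2}$ to a density $\rho$ of $\mu$, with
$$|\rho-\rho_{r_j}|+r_j|\nabla\rho_{r_j}|\le Cr_0^{-n}r_j^{\gamma/2}.$$
So $\rho$ is Hölder continuous of exponent $\gamma/2$, with norm bounded by a constant times a negative power of $t$. ∎

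Theorem 2 is now reduced to proving (P) under each of the three hypotheses.

## III. THE SUBELLIPTIC CASE

**PROPOSITION 9.** *Hypothesis (H3) implies (P).*

*Proof.* We may assume $s<\frac12$ in (4).

a) Multiply the coefficients by a smooth cutoff equal to $1$ on $B_R$. Add noise fields $\psi\partial_1,\dots,\psi\partial_n$, where $\psi$ is smooth, vanishes on $B_{R/4}$ and equals $1$ outside $B_{R/2}$. By a partition of unity, (4) now holds for all $v\in H^1(\mathbb R^n)$.

Next mollify the coefficients at scale $\eta$ and add noise fields $\eta\partial_1,\dots,\eta\partial_n$. Mollification moves each field by at most $C\eta$, so (4) holds uniformly in $\eta$. It suffices to prove (5) for these equations with constants independent of $\eta$. They are smooth and uniformly elliptic. The density $\rho_t$ of $X^x_t$ is therefore positive and rapidly decreasing with its derivatives, which justifies the computations below.

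b) We use the method of Nash [17]; for energy estimates with irregular coefficients see also [15]. Let $\mathcal L$ be the generator and $\Gamma(v)=\sum_j(\sigma_j\cdot\nabla v)^2$. For a single field $\sigma$, integration by parts gives
$$\int\nabla^2g(\sigma,\sigma)=-2\int(\operatorname{div}\sigma)\,\sigma\cdot\nabla g+\int g\,\big(\operatorname{tr}[(\nabla\sigma)^2]-(\operatorname{div}\sigma)^2\big).$$
The second derivatives of $\sigma$ have disappeared, and $g$ is differentiated only along $\sigma$. Consequently
$$\Big|\int\mathcal L(v^2)\Big|\le C\int\big(|v|\,\Gamma(v)^{1/2}+v^2\big).$$
Let $p\ge2$, $v=\rho_t^{p/2}$ and $y(t)=\int v^2$. By the chain rule, the last inequality and (4),

$$y'=p\int\rho_t\,\mathcal L(\rho_t^{p-1})=(p-1)\int\mathcal L(v^2)-\frac{2(p-1)}p\int\Gamma(v)\le-c\|v\|_{H^s}^2+C_p\,y.\tag{10}$$

Sobolev's inequality and interpolation with $\int\rho_t=1$ give $\|v\|^2_{H^s}\ge cy^{1+\beta}$, where $\beta=\frac{2s}{n(p-1)}$. Thus $y\le C_pt^{-1/\beta}$ for $t\le1$, and

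$$\|\rho_t\|_{L^p}\le C_p\,t^{-n/(2s)},\qquad t\le1,\tag{11}$$

uniformly in $x\in\mathbb R^n$. The exponent does not depend on $p$.

c) Integrating (10) with $p=2$, we find $\tau\in[\varepsilon/2,\varepsilon]$ such that $\|\rho_\tau\|_{H^s}\le C\varepsilon^{-N_0}$, where $N_0=\frac12+\frac n{2s}$. The mass of $\rho_\tau$ outside $B(x,1)$ is at most $C\varepsilon$. So for $r\le1$,
$$\|\rho_\tau-\rho_\tau*\phi_r\|_{L^1}\le C(r^s\varepsilon^{-N_0}+\varepsilon),\qquad\|\nabla(\rho_\tau*\phi_r)\|_{L^1}\le C/r.$$
The choice $r^s=\varepsilon^{N_0+1}$ gives, for $g\in C^1_b$ and some $N$,
$$|P_\tau\nabla g(x)|\le C(\varepsilon^{-N}\|g\|_\infty+\varepsilon\|\nabla g\|_\infty).$$
Moreover $\nabla P_tf(x)=\mathbb E[\nabla f(X^x_t)J_t]$ and $\|J_t-\mathrm{Id}\|_p\le C_p\sqrt t$, whence

$$|\nabla P_tf(x)-P_t\nabla f(x)|\le C_q\sqrt t\,\|\nabla f(X^x_t)\|_q.\tag{12}$$

Taking $g=P_{\varepsilon-\tau}f$ and using (12), we obtain (6).

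d) Proposition 6 now applies. Together with (11) it gives, for $x$ near $x_0$,
$$|\nabla P_\varepsilon f(x)|\le C\varepsilon^{-N}\|P_{\varepsilon/2}f\|_\infty\le C_q\,\varepsilon^{-N-n/(2s)}\|f\|_{L^q}.$$
By (12) this implies (5). ∎

## IV. DISCONTINUOUS BRACKETS

The classical proof differentiates the inverse of the Malliavin matrix, which requires second derivatives of all the coefficients. We shall instead construct explicit variations of the Brownian path that move the solution approximately in a prescribed direction.

A. Assume (H1) or (H2). Multiply the coefficients by a smooth cutoff, equal to $1$ near $x_0$ and supported where the hypothesis applies. Then mollify them at a small scale $\eta$. It suffices to prove (5) uniformly in $\eta$.

From now on "bounded" and "Lipschitz" are meant uniformly in $\eta$, and all the fields considered are bounded. We write $Z=O(\beta)$ if $\|Z\|_p\le C_p\beta$ for every finite $p$. This bound must be uniform in $\eta$, in small $\varepsilon$, in the time parameters, and in $x$ in a neighbourhood of $x_0$. The neighbourhood will be reduced finitely many times.

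Put $K_s=J_s^{-1}$. For times at most $1$, the processes $J$ and $K$ are $O(1)$, and the increments of $X,J,K$ over an interval of length $d$ are $O(\sqrt d)$. Itô's formula gives

$$d\big(K_sV(X_s)\big)=\sum_{i=1}^mK_s\,T_iV(X_s)\,dW^i_s+K_s\,T_0V(X_s)\,ds.\tag{13}$$

Let $H=L^2(\mathbb R_+;\mathbb R^m)$, let $D$ be the Malliavin derivative and $\delta$ its adjoint (cf. [18]). A *variation* is an element $h$ of the domain of $\delta$, depending measurably on $x$. Its *size* is $|h|_H+|\delta h|$ and its *effect* is
$$I(h)=\sum_j\int K_s\sigma_j(X_s)\,h^j_s\,ds.$$
If $h$ is supported in $[0,T]$, then $\langle DX_T,h\rangle_H=J_TI(h)$. Hence, for $f\in C^1_b$,

$$\mathbb E\,[\nabla f(X_T)\,J_T\,I(h)]=\mathbb E\,[f(X_T)\,\delta h].\tag{14}$$

**DEFINITION 10.** *A family of random vectors $Z(\varepsilon,x)$ is attainable if, for some $N$, there are variations supported in $[0,2\varepsilon]$, of size $O(\varepsilon^{-N})$, with effect $Z+O(\sqrt\varepsilon)$. A field $V$ is attainable if the family $V(x)$ is.*

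The field $\sigma_j$ is attainable: take $h^j=\varepsilon^{-1}\mathbf 1_{[0,\varepsilon]}$ and the other components zero. If all constant fields are attainable, then (14) and Hölder's inequality give (5). This is what we have to prove.

Variations can be added and integrated with respect to a parameter. We use two further operations.

(i) *Multiplication.* We have $I(Gh)=G\,I(h)$ and $\delta(Gh)=G\,\delta h-\langle DG,h\rangle_H$. The size thus remains polynomial in $1/\varepsilon$ if $G$ and $|DG|_H$ are.

(ii) *Shift.* Let $V$ be an attainable field, let $s\le\frac32\varepsilon$, and let $\lambda=O(1)$ be $\mathcal F_s$-measurable. Then there is a variation supported in $[0,2\varepsilon]$, of polynomial size, with effect
$$\lambda K_sV(X_s)+O(\varepsilon^2).$$
To obtain it, take the variation that attains $V$ with $\varepsilon^4$ in place of $\varepsilon$. Evaluate it at the point $X_s$ and the path $W_{s+\cdot}-W_s$, and translate it by $s$ in time. Then multiply it by $\lambda$ and by the indicator that $X_s$ lies in the relevant neighbourhood. Conditioning on $\mathcal F_s$ shows that the divergence is the shifted divergence times the same factors, so no derivative of $\lambda$ occurs. The effect is given by the flow property and (2).

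For a field $Y$ we write $\overline Y=\varepsilon^{-1}\int_0^\varepsilon Y(X_s)\,ds$. If $Y$ is Lipschitz, $\overline Y=Y(x)+O(\sqrt\varepsilon)$, so $Y$ is attainable if and only if $\overline Y$ is. We call a field *tame* if it is a finite sum of Lipschitz fields and of terms $\nabla g\,V$, where $g$ is a Lipschitz map and $V$ is a Lipschitz attainable field.

**LEMMA 11.** *Let $V$ be a Lipschitz attainable field. For $1\le i\le m$, the field $T_iV$ is tame and $\overline{T_iV}$ is attainable. The same holds for $i=0$ if $V$ and the $\sigma_j$ are bounded in $W^{2,\infty}$.*

**LEMMA 12.** *Let $\mathbf Y$ be a matrix whose columns $Y_\alpha$ are tame, with $\overline{Y_\alpha}$ attainable, and let $e\in\mathbb R^n$. Suppose there are $R,C$, independent of $\eta$, such that for every $A$ in the closed convex hull of $\mathbf Y(B_R)$ one can solve $Ac=e$ with $|c|\le C$. Then the constant field $e$ is attainable.*

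We postpone the proofs of these lemmas and first complete that of Theorem 2.

**PROPOSITION 13.** *Each of the hypotheses (H1) and (H2) implies (P).*

*Proof.* 1) Assume (H1). Let $(I,i)$ be a word of type $(k,l)$. By the count of derivatives in Part I, $V_{j,I}$ is Lipschitz. If $i=0$, then $V_{j,I}$ and the noise fields are bounded in $W^{2,\infty}$. Lemma 11 and induction on the length of the word show that all the columns of $\mathbf V$ are tame and have attainable averages.

By the same count, each monomial of $\mathbf V$ contains at most one factor which is a derivative of order $k$ of some $\sigma_j$ or of order $l$ of $b$. Its other factors are Lipschitz. Near $x_0$, the matrix formed with the mollified coefficients is therefore within $C\eta$ of the mollification of the original matrix.

Hence, for small $R$ and $\eta$, the closed convex hull of its values on $B_R$ lies in any prescribed neighbourhood of the compact set $\operatorname{co}_{x_0}\mathbf V$ of (H1). Its elements then have uniformly bounded right inverses, and Lemma 12 applies to every $e$.

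2) Assume (H2). Lemma 12 with $\mathbf Y=(\sigma_1,\dots,\sigma_m)$ shows that the vectors of $F_1$ are attainable. Suppose that those of $F_a$ are, and let $e\in F_a$. Since the $\sigma_j$ take their values in $F_1$,
$$J_\varepsilon e=Z+\int_0^\varepsilon\nabla b(X_s)J_se\,ds,\qquad Z=e+\sum_j\int_0^\varepsilon\nabla\sigma_j(X_s)J_se\,dW^j_s\in F_a.$$
Multiplying by $K_\varepsilon/\varepsilon$, we find
$$\varepsilon^{-1}(e-K_\varepsilon Z)=\overline{\nabla b\,e}+O(\sqrt\varepsilon).$$
The coordinates of $Z$ in a basis $(e_\alpha)$ of $F_a$ are $\mathcal F_\varepsilon$-measurable and $O(1)$. By (ii), the left side is attainable. The field $\nabla b\,e$ is tame by definition.

Take for $\mathbf Y$ the matrix with columns $e_\alpha$ and $\nabla b\,e_\alpha$. For small $R$ and $\eta$, the matrices in the closed convex hull of $\mathbf Y(B_R)$ have their range in $F_{a+1}$. By (H2) and compactness they map onto $F_{a+1}$, with uniformly bounded right inverses. By Lemma 12 the vectors of $F_{a+1}$ are attainable, and the induction is complete. ∎

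B. Both lemmas rest on the following observation. Let $d\le\varepsilon\le1$, and let $\zeta_s=O(1)$ be a measurable process with $\zeta_s$ measurable for $\mathcal F_{s+d}$. Then

$$\mathbb E[\zeta_s\mid\mathcal F_s]=O(\sqrt d)\quad\Longrightarrow\quad\int_0^\varepsilon\zeta_s\,ds=O(\sqrt d).\tag{15}$$

Indeed, subtract the conditional expectations and group the times $s=r+jd$, for fixed $r\in[0,d[$. Each group is a sum of at most $1+1/d$ martingale differences, so it is $O(d^{-1/2})$ by Burkholder's inequality. Integration in $r$ gives (15).

We shall take $d=\varepsilon^3$, so that $\sqrt d/\varepsilon=\sqrt\varepsilon$.

*Proof of Lemma 11.* Put $Y_s=K_sV(X_s)$.

1) Let $i\ge1$. The field $T_iV=\nabla V\,\sigma_i-\nabla\sigma_i\,V$ is tame. Consider the regularized covariation of Russo and Vallois [20],
$$Z=\frac1{\varepsilon d}\int_0^\varepsilon(Y_{s+d}-Y_s)(W^i_{s+d}-W^i_s)\,ds.$$
It is attainable by (i) and (ii), the error being $O(\varepsilon^2d^{-1/2})=O(\sqrt\varepsilon)$. We show that $Z=\overline{T_iV}+O(\sqrt\varepsilon)$, using only first derivatives of $V$. Put
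$$\begin{aligned}\zeta_s={}&\frac1d(Y_{s+d}-Y_s)(W^i_{s+d}-W^i_s)-K_{s+d}\,(\nabla V\sigma_i)(X_{s+d})\\&+\frac1d\int_s^{s+d}K_r\,(\nabla\sigma_iV)(X_r)\,dr.\end{aligned}$$
For every starting point $x\in\mathbb R^n$, the equation of $K$ gives
$$Y_d-Y_0=V(X_d)-V(x)-\sum_j\int_0^d(\nabla\sigma_jV)(X_r)\,dW^j_r+O(d).$$
Multiply by $W^i_d/d$ and take expectations. The stochastic integrals contribute $-d^{-1}\,\mathbb E\int_0^d(\nabla\sigma_iV)(X_r)\,dr$. Formula (14) with $h^i=d^{-1}\mathbf 1_{[0,d]}$ gives
$$d^{-1}\,\mathbb E[V(X_d)W^i_d]=\mathbb E\,(\nabla V\sigma_i)(X_d)+O(\sqrt d).$$
Thus $\mathbb E\zeta_0=O(\sqrt d)$ uniformly in $x$. By the flow property, $\mathbb E[\zeta_s\mid\mathcal F_s]=O(\sqrt d)$, and (15) applies.

The last two terms of $\zeta_s$ have integral $-\int_0^\varepsilon K_sT_iV(X_s)\,ds+O(d)$ over $[0,\varepsilon]$. Since $K_s=\mathrm{Id}+O(\sqrt\varepsilon)$, the claim follows.

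2) Let $i=0$. Formula (3) and the identity
$$\nabla^2V(\sigma_j,\sigma_j)=\nabla(\nabla V\sigma_j)\,\sigma_j-\nabla V\,\nabla\sigma_j\,\sigma_j$$
show that $T_0V$ is tame. The fields $T_jV$, $j\ge1$, are now Lipschitz, hence attainable by 1). By (13),
$$\overline{T_0V}=\frac1\varepsilon\Big(Y_\varepsilon-Y_0-\sum_j\int_0^\varepsilon K_sT_jV(X_s)\,dW^j_s\Big)+O(\sqrt\varepsilon).$$
Replace the stochastic integrals by their left Riemann sums with mesh between $\varepsilon^2/2$ and $\varepsilon^2$. This changes them by $O(\varepsilon^{3/2})$. The resulting expression is attainable by (i) and (ii). Here we use (ii) with $\varepsilon^6$ in place of $\varepsilon^4$, so that each error is $O(\varepsilon^3)$ and the total error is $O(\varepsilon^2)$. ∎

*Proof of Lemma 12.* 1) We first show that the time average of a tame field is close to a differentiable functional. This is a quantitative form of closability, the property by which the chain rule is extended to Lipschitz functions in [3] and [4].

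Let $V$ be a Lipschitz attainable field, with exponent $N$. Let $g$ be smooth, with $|\nabla g|\le C$ and $|g|\le Cd^{N+1/2}$. Apply (14) on $[0,d]$ to $g$ and to the variation that attains $V$. Since $J_dI(h)=V(X_d)+O(\sqrt d)$, we get $|P_d(\nabla g\,V)|\le C\sqrt d$ near $x_0$. Then (2) and (15), with $\zeta_s=(\nabla g\,V)(X_{s+d})$, give
$$\overline{\nabla g\,V}=O(\sqrt\varepsilon).$$

In each term $\nabla g\,V$ of $\mathbf Y$, replace $g$ by its mollification $\tilde g$ at scale $d^{N+1/2}$, and apply the above to $g-\tilde g$. We obtain a bounded matrix field $\tilde{\mathbf Y}$ whose Lipschitz constant is polynomial in $1/\varepsilon$. The time averages $A$ of $\mathbf Y$ and $\tilde A$ of $\tilde{\mathbf Y}$ satisfy $A-\tilde A=O(\sqrt\varepsilon)$. Since $|DX_s|_H=O(1)$, the norm $|D\tilde A|_H$ is polynomial in $1/\varepsilon$.

2) Let $c=\tilde A^{\mathsf T}(\tilde A\tilde A^{\mathsf T}+\varepsilon\,\mathrm{Id})^{-1}e$. This vector minimizes
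$$Q(c)=|\tilde Ac-e|^2+\varepsilon|c|^2 .$$
If $X$ stays in $B_R$ up to time $\varepsilon$, then $A$ lies in the closed convex hull of $\mathbf Y(B_R)$. Comparison with the solution given by the hypothesis yields $Q(c)\le C(|A-\tilde A|^2+\varepsilon)$. On the complementary event, whose probability is smaller than any power of $\varepsilon$, we have $Q(c)\le|e|^2$.

Thus $Q(c)=O(\varepsilon)$. It follows that $c=O(1)$ and $Ac=e+O(\sqrt\varepsilon)$. Moreover $|Dc|_H$ is polynomial in $1/\varepsilon$. If $h_\alpha$ attains $\overline{Y_\alpha}$, then by (i) the variation $\sum_\alpha c_\alpha h_\alpha$ attains $e$. ∎

**Remark 14.** *The convex hull cannot be omitted from (H1).*

In the plane of $(x_1,x_3)$, decompose $\{x_3\ne0\}$ into Whitney squares with sides parallel to the diagonals. Let $g$ be the distance to the union of their boundaries and of the line $x_3=0$. In $\mathbb R^3$ take
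$$b=0,\qquad\sigma_1=\partial_1,\qquad\sigma_2=\partial_2+g(x_1,x_3)\,\partial_3.$$
These fields are Lipschitz, and almost everywhere
$$|\det(\sigma_1,\sigma_2,[\sigma_1,\sigma_2])|=|\partial_1g|=1/\sqrt2 .$$
Yet a solution starting from the plane $x_3=0$ never leaves it.

**Remark 15.** *In Theorem 2, the Lipschitz condition on $b$ cannot be replaced by a Hölder condition of any fixed exponent $\alpha<1$.*

In $\mathbb R^2$ take $\sigma_1=\partial_1$ and $\sigma_2=\sin^r(x_1)\,\partial_2$, which are smooth and bracket generating. Take the monotone drift $b=-\operatorname{sgn}(x_2)|x_2|^\alpha\partial_2$, and start from the origin. Put
$$m_s=-\int_s^1\sin^r(W^1_u)\,dW^2_u,\qquad\beta(s)=c(1-s)^{1/(1-\alpha)},$$
with $c$ so small that $\beta^\alpha\ge2|\beta'|$. Suppose that $|m|<\beta+w$ on $[0,1]$, where $w>0$. The function $y=X^2-m$ satisfies $|y|'\le-\beta^\alpha\le2\beta'$ wherever $|y|>2\beta+w$. Hence $|y|\le2\beta+w$ throughout, and $|X^2_1|\le w$.

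Condition on $W^1_1=a$. For $a=0$ and any $\kappa>0$, the bound $|W^1_s|\le\kappa(1-s)^{1/3}$ holds on $[0,1]$ with positive probability. Given $W^1$, the process $m_s$ is a Brownian motion $\tilde W$ evaluated at time $\int_s^1\sin^{2r}(W^1_u)\,du$. The bound $|\tilde W_u|\le u^{1/3}$ on $[0,1]$ also has positive probability. So if $2r/9\ge1/(1-\alpha)$, the event $|m|\le\beta$ has conditional probability $p_0>0$.

The conditional law of $m$ depends continuously on $a$. For each $w$, the event $|m|<\beta+w$ therefore has conditional probability at least $p_0/2$ when $a$ is small. Consequently
$$\liminf_{\ell\downarrow0}\ \ell^{-1}\,\mathbb P\big(|X^1_1|\le\ell,\ |X^2_1|\le w\big)\ge c'>0,$$
with $c'$ independent of $w$. The law of $X_1$ has no bounded density near the origin.
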